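\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Levi}{\mathcal{L}}
\newcommand{\Cobs}{C_{\mathrm{obs}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{pr}{Proposition}[section]
\newtheorem{tm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[pr]{Definition}
\newtheorem{rmk}[pr]{Remark}
\numberwithin{equation}{section}
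\allowdisplaybreaks

\begin{document}

\title{Sharp small-time observability of the Schr\"odinger equation\\ in the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the observability constant of the free Schr\"odinger equation on $\T^d=\R^d/(2\pi\Z)^d$. For every nonempty open observation set it grows at most like $e^{C/T}$ as $T\to0$, which is the optimal rate. For a small rectangle $\omega$ it is at most $\exp\big(C\log(e/|\omega|)/(T|\omega|)\big)$, whereas the previous bound was a tower of $d$ exponentials. For a small ball of radius $r$ in dimension $d\geq3$ and for $T\leq r^2$, its logarithm is comparable to $r^{2-d}/T$, with constants depending only on $d$. The upper bounds come from H\"ormander's $L^2$ estimates, applied with plurisubharmonic weights adapted to the resonances of the equation.
\end{abstract}

\section{Introduction}

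A solution of the Schr\"odinger equation on the torus $\T^d=\R^d/(2\pi\Z)^d$ can be stably recovered from its values on any nonempty open set $\omega$ during any time interval $(0,T)$. The recovery becomes more expensive when $T$ or $\omega$ shrinks, and the purpose of this article is to measure this cost.

\medskip

The equation under study is
\begin{equation}\label{eq:schro}
\left\{
\begin{array}{ll}
i\partial_t u-\Delta u=0, & (t,x)\in\R\times\T^d,\\
u(0,\cdot)=u_0\in L^2(\T^d),
\end{array}
\right.
\end{equation}
and $\Cobs(T,\omega)$ denotes the \emph{smallest} constant such that
\begin{equation}\label{eq:obs}
\|u_0\|_{L^2(\T^d)}^2\leq \Cobs(T,\omega)\int_0^T\|e^{-it\Delta}u_0\|_{L^2(\omega)}^2\,dt\qquad\text{for all }u_0\in L^2(\T^d).
\end{equation}
It is nonincreasing in $T$ and in $\omega$. Our first result deals with rectangles.

\begin{tm}\label{thm:rect}
Let $d\geq1$. There is a constant $C$, depending only on $d$, with the following property. Let $0<T\leq1$, let $\omega\subset\T^d$ be a product of $d$ open intervals with $0<|\omega|<1$, and put $\ell=\log(e/|\omega|)$. Then
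\begin{equation}\label{eq:rect}
\log\Cobs(T,\omega)\leq C\ell\Big(\frac1{|\omega|}+\frac{\sigma}{T}\Big),
\qquad
\sigma=\begin{cases}1&\text{if }d=1,\\ \ell&\text{if }d=2,\\ |\omega|^{\frac2d-1}&\text{if }d\geq3.\end{cases}
\end{equation}
In particular,
\begin{equation}\label{eq:rectsimple}
\Cobs(T,\omega)\leq\exp\Big(\frac{2C\log(e/|\omega|)}{T|\omega|}\Big).
\end{equation}
\end{tm}

For balls we prove two-sided estimates.

\begin{tm}\label{thm:ball}
Let $d\geq2$. There are $c,C>0$ and $r_0\in(0,1/2)$, depending only on $d$, such that the following holds for $x_0\in\T^d$, $0<r\leq r_0$ and $0<T\leq1$.
\begin{enumerate}[label=(\roman*)]
\item If $d\geq3$, then
\begin{equation}\label{eq:ball3}
\frac{c}{T\,r^{d-2}}\leq\log\Cobs\big(T,B(x_0,r)\big)\leq C\Big(\frac{1}{T\,r^{d-2}}+\frac1{r^d}\Big).
\end{equation}
In particular, $\log\Cobs(T,B(x_0,r))$ is comparable to $r^{2-d}/T$ in the whole range $0<T\leq r^2$.
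\item If $d=2$, then
\begin{equation}\label{eq:ball2}
\frac{c\log(1/r)}{T}\leq\log\Cobs\big(T,B(x_0,r)\big)\leq C\Big(\frac{\log^2(1/r)}{T}+\frac{\log(1/r)}{r^2}\Big).
\end{equation}
\end{enumerate}
\end{tm}

\begin{rmk}\label{rmk:open}
Every nonempty open set $\omega\subset\T^d$ contains a rectangle, so Theorem~\ref{thm:rect} gives
\begin{equation}\label{eq:fast}
\Cobs(T,\omega)\leq e^{C_\omega/T},\qquad 0<T\leq1.
\end{equation}
Miller \cite[Theorem 1.1]{Mil04} proved that $\liminf_{T\to0}T\log\Cobs(T,\omega)>0$ as soon as $\omega$ is not dense. Hence $\log\Cobs(T,\omega)$ has exact order $1/T$ for every nonempty, non-dense open subset of $\T^d$.
\end{rmk}

\paragraph*{Bibliographical comments on observability in the torus.}

The finiteness of $\Cobs(T,\omega)$ for all nonempty open sets is due to Jaffard \cite{Jaf90} in dimension two, after the work of Haraux \cite{Har89} on strips, and to Komornik in higher dimensions, see \cite{KL05}. These proofs use the theory of nonharmonic Fourier series of Ingham \cite{Ing36} and Kahane \cite{Kah62}. The analogous statement for eigenfunctions is due to Connes \cite{Con76}.

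Potentials were treated by Burq and Zworski \cite{BZ12}, Bourgain, Burq and Zworski \cite{BBZ13}, Anantharaman and Maci\`a \cite{AM14}, and Bourgain \cite{Bou14}. Rough observation sets were treated by Burq and Zworski \cite{BZ19} and by Burq and Zhu \cite{BZ25}.

Much less is known about the size of the constant. Miller \cite{Mil04,Mil05} obtained \eqref{eq:fast} under the geometric control condition, and also in product situations such as a strip $I\times\T^{d-1}$. Tenenbaum and Tucsnak \cite{TT09} gave explicit bounds for fast boundary observation in a planar rectangle, using lattice point estimates. Tao \cite{Tao21} studied small discs in $\T^2$, observed during a full period of the flow. Germain, Moyano and Zhu \cite{GMZ24} studied the mass of toral eigenfunctions in small balls.

\paragraph*{Comparison of our results with earlier estimates.}

The closest work is that of Le Balc'h and Yu \cite{LBY26}. For the rectangles of Theorem~\ref{thm:rect} and $0<T<1$, they proved
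\begin{equation}\label{eq:tower}
\Cobs(T,\omega)\leq C\,\underbrace{\exp\circ\cdots\circ\exp}_{d\text{ times}}\Big(\frac{C}{(T|\omega|)^{C'}}\Big),\qquad C,\,C'>1 .
\end{equation}
They make the cluster decomposition of \cite{Bou14,BZ25} quantitative, and each step of their induction on the dimension costs one exponential. We know of no improvement of \eqref{eq:tower} in the literature. Estimate \eqref{eq:rectsimple} has a single exponential in every dimension, and the power of $T$ in it cannot be lowered. To our knowledge, \eqref{eq:fast} is new for a small ball in every dimension $d\geq2$.

Miller's lower bound for $\liminf T\log\Cobs$ is a multiple of the squared maximal distance to $\omega$, so it stays bounded as $\omega$ shrinks. Theorem~\ref{thm:ball} shows that the true rate is unbounded when $d\geq2$, and that its order is $r^{2-d}$ when $d\geq3$.

Our results have the following limits. When $d=1$, Theorem~\ref{thm:rect} does not improve the small-time rate given by \cite{Mil04,Mil05}. When $d=2$ and $T\leq r^2$, the two sides of \eqref{eq:ball2} differ by a factor $\log(1/r)$. When $r^2\ll T\leq1$, the two sides of \eqref{eq:ball3} and \eqref{eq:ball2} do not match, and we do not determine the true order. For $d=2$ and the longer time $T=2\pi$, Tao's bound $\log\Cobs\leq\exp\big(C\log(1/r)/\log\log(1/r)\big)$ is smaller than the one that follows from \eqref{eq:ball2}.

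\paragraph*{Applications of our results.}

By the Hilbert Uniqueness Method \cite{Cor07}, inequality \eqref{eq:obs} is equivalent to exact controllability with cost $\Cobs(T,\omega)^{1/2}$. Thus \eqref{eq:fast} has the following dual form.

\begin{cor}\label{cor:control}
Let $\omega\subset\T^d$ be open and nonempty, let $0<T\leq1$, and let $\psi_0,\psi_1\in L^2(\T^d)$. There is a control $h\in L^2((0,T)\times\omega)$ with
\[
\|h\|_{L^2((0,T)\times\omega)}\leq e^{C_\omega/T}\big(\|\psi_0\|_{L^2(\T^d)}+\|\psi_1\|_{L^2(\T^d)}\big)
\]
such that the solution of $i\partial_t\psi-\Delta\psi=h1_\omega$, $\psi(0)=\psi_0$, satisfies $\psi(T)=\psi_1$.
\end{cor}

Estimate \eqref{eq:fast} is also hypothesis (H2) in the work of Huang, Quan and Wang \cite{HQW26} on optimal stabilization prefactors. Their Theorem 1.1 therefore applies to every nonempty, non-dense open subset of $\T^d$.

A further consequence concerns eigenfunctions.

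\begin{cor}\label{cor:eigen}
Let $d\geq3$, and let $f\neq0$ satisfy $-\Delta f=\lambda^2f$ on $\T^d$ with $\lambda\geq1$. Then
\begin{equation}\label{eq:eigen}
\|f\|_{L^2(\T^d)}^2\leq \exp(Cr^{-d})\,\|f\|_{L^2(B(x_0,r))}^2,\qquad x_0\in\T^d,\quad 0<r\leq r_0,
\end{equation}
and the order of vanishing of $f$ at any point is at most $C\lambda^{d/(d+1)}$. The constant $C$ depends only on $d$.
\end{cor}

For $d\geq4$, an estimate like \eqref{eq:eigen} is proved in \cite{GMZ24} when $r>\lambda^{-\delta(d)}$, with $r^{-h(d)-\eps}$ in place of $r^{-d}$, where $h(4)=6$ and $h(d)$ grows factorially. For $d=3$ and $r>\lambda^{-1/12+\eps}$ their estimate is stronger than \eqref{eq:eigen}. The general upper bounds for the order of vanishing in \cite{DF88,GMZ24} are linear in $\lambda$. Corollary~\ref{cor:eigen} saves a power, but does not reach the exponent $(d-2)/(d-1)$ conjectured in \cite{GMZ24}.

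\paragraph*{Strategy of the proof.}

We use neither clusters nor induction on the dimension. By duality, \eqref{eq:obs} is an interpolation problem at the points $p_n=(n,|n|^2)$, $n\in\Z^d$, for entire functions on $\C^{d+1}$ of small exponential type. We solve it with H\"ormander's theorem, using a weight that has a logarithmic pole at each $p_n$.

Let $\omega$ be a cube of side $2r$. The exponential type provides enough curvature to separate $p_n$ from $p_{n+k}$, unless $|k|\lesssim1/r$ and $|k\cdot n|\lesssim 1/T+|k|^2$. So all the difficulty lies in finitely many slabs, one for each short vector $k$. In the slab attached to $k$ we add a subharmonic function of the single variable $k\cdot z$, whose mass is of order $1+1/(T|k|^2)$. For $d\geq3$ the total mass is
\[
\sum_{0<|k|\lesssim1/r}\Big(1+\frac1{T|k|^2}\Big)\approx \frac1{r^d}+\frac1{Tr^{d-2}},
\]
which explains \eqref{eq:ball3}. Simply adding these functions loses a logarithm, because all the slabs meet near the origin. This suffices for Theorem~\ref{thm:rect}. To remove the loss, we glue each dyadic family of slabs to an isotropic weight near the origin. The lower bounds come from solutions that vanish to high order at one point of space-time.

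Several ingredients are borrowed. Weights with logarithmic poles go back to Bombieri \cite{Bom70}, and their use for interpolation is standard, see for instance Berndtsson and Ortega-Cerd\`a \cite{BO95}. Making a weight subharmonic by adding a multiple of $|\Im\zeta|$ belongs to Beurling--Malliavin theory \cite{BM62}; Cohen \cite{Coh25} combines this idea with H\"ormander's theorem in several variables. Resonances with short lattice vectors are central in \cite{AM14,Bou14,BZ25}. Our lower bound is a space-time version of the dimension count in \cite{GMZ24}. What we add is the construction of the weights in Sections~\ref{sec:rect} and~\ref{sec:cube}, together with the cells of Section~\ref{sec:cells} that link them to observability.

\section{Preliminary tools}

Throughout, $D=d+1$, and $c,C$ are positive constants that depend only on $d$ and may change from line to line. Points of $\C^D$ are written $Z=(z,z_D)$ with $z=(z_1,\dots,z_d)\in\C^d$. We put $\eta_j=\Im z_j$ and $k\cdot z=\sum_{j\leq d}k_jz_j$. The Levi form of a function $\varphi$ is
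\[
\Levi\varphi(Z;v)=\sum_{j,l}\frac{\partial^2\varphi}{\partial z_j\partial\bar z_l}(Z)\,v_j\overline{v_l}.
\]
When $\varphi$ is not smooth, inequalities for $\Levi\varphi$ are meant in the sense of distributions.

\subsection{Two facts about entire functions}

The first fact is H\"ormander's $L^2$ estimate \cite[Theorem 2.2.1$'$]{Hor65}, in the following special case.

\begin{tm}[H\"ormander]\label{thm:hormander}
Let $\varphi$ be plurisubharmonic on $\C^D$, and assume that $\Levi\varphi(Z;v)\geq\kappa(Z)|v|^2$ for a positive continuous function $\kappa$. Let $f\in C_c^\infty(\C^D)$ be such that the right-hand side below is finite. Then there is $g\in L^2_{\mathrm{loc}}(\C^D)$ with $\bar\partial g=\bar\partial f$ and
\[
\int_{\C^D}|g|^2e^{-\varphi}\leq2\int_{\C^D}|\bar\partial f|^2\,\kappa^{-1}e^{-\varphi}.
\]
\end{tm}

The second is a form of the Paley--Wiener theorem.

\begin{lm}\label{lem:PW}
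Let $r_1,\dots,r_D\in(0,\pi]$, and let $F$ be an entire function on $\C^D$ with
\[
I:=\int_{\C^D}|F|^2e^{-2\sum_{j}r_j|\eta_j|}<\infty .
\]
Then $F(Z)=\int_{\R^D} h(X)e^{-iX\cdot Z}\,dX$ for some $h\in L^2(\R^D)$ supported in $\prod_j[-r_j,r_j]$, and $\|h\|_{L^2}^2\leq CI$.
\end{lm}

\begin{proof}
Let $\mathbb D_Z$ be the unit polydisc centred at $Z$. The mean value inequality gives
\[
|F(Z)|^2\leq Ce^{2\sum_jr_j|\eta_j|}\int_{\mathbb D_Z}|F(Z')|^2e^{-2\sum_jr_j|\Im z_j'|}.
\]
Hence $|F(Z)|\leq CI^{1/2}e^{\sum_jr_j|\eta_j|}$. Integrating the same inequality over $Z\in\R^D$ gives $\|F\|_{L^2(\R^D)}^2\leq CI$. By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Hor90}, $F$ is the Fourier--Laplace transform of a distribution $h$ supported in the box. Plancherel's theorem gives the bound on $h$.
\end{proof}

\subsection{Elementary weights}

Fix $\chi\in C_c^\infty(\{Z\in\C^D:|Z|<1\})$ with $0\leq\chi\leq1$ and $\chi=1$ for $|Z|\leq1/2$, and set
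\[
\gamma(Z)=2D\,\chi(Z)\log|Z|\leq0 .
\]
This function is compactly supported, smooth away from $0$, and plurisubharmonic for $|Z|<1/2$. So there is $A_0\geq1$, depending only on $d$, such that
\begin{equation}\label{eq:gamma}
\Levi\gamma(Z;v)\geq-\frac{A_0}{4D^2}|v|^2 .
\end{equation}
We fix this constant and put $A=24A_0$. Note that $e^{-\gamma}=|Z|^{-2D}$ is not integrable near $0$.

The next lemma is the building block of our weights. It produces curvature on a rectangle while growing slowly in the imaginary direction.

\begin{lm}\label{lem:theta}
Let $0<b\leq a$ and $R>0$. There is a smooth subharmonic function $\theta=\theta_{a,b,R}$ on $\C$ such that
\begin{equation}\label{eq:thetacurv}
\frac{\partial^2\theta}{\partial\zeta\,\partial\bar\zeta}\geq\frac1{b^2}\qquad\text{for }|\Re\zeta|\leq a,\ |\Im\zeta|\leq b,
\end{equation}
and, for all $\zeta\in\C$ and with an absolute constant $C$,
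\begin{equation}\label{eq:thetasize}
-C\,\frac ab\,\log\Big(2+\frac{R}{\max(a,|\zeta|)}\Big)\leq\theta(\zeta)\leq C\,\frac ab\Big(1+\frac{|\Im\zeta|}{R}\Big).
\end{equation}
\end{lm}

\begin{proof}
We may assume $R\geq a$, since the function built for $R=a$ also works for $R<a$ after doubling $C$. Write $\zeta=x+iy$. For $s>0$ put
\[
H_s(\zeta)=\log\big|x+i(|y|+s)\big| .
\]
This function is continuous, and harmonic off the real axis. The jump of its normal derivative gives $\Delta H_s=\frac{2s}{x^2+s^2}\,dx\otimes\delta_{y=0}$. Also $\Delta|y|=2\,dx\otimes\delta_{y=0}$. Since $R/(x^2+R^2)\leq1/R$, the function
\[
\theta_0=H_a-H_R+\frac{|y|}{R}
\qquad\text{satisfies}\qquad
\Delta\theta_0\geq\frac{2a}{x^2+a^2}\,dx\otimes\delta_{y=0}.
\]
With $\zeta'=x+i|y|$ we have $\max(a,|\zeta|)\leq|\zeta'+ia|\leq|\zeta'+iR|\leq|\zeta'+ia|+R$. Therefore
\[
-\log\Big(1+\frac R{\max(a,|\zeta|)}\Big)\leq\theta_0(\zeta)\leq\frac{|y|}R .
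\]

Fix a smooth radial function $\rho\geq0$ of integral one, supported in $\{|\zeta|\leq3\}$, with $\rho\geq c_0>0$ on $\{|\zeta|\leq2\}$. Let $\theta_1=\theta_0*\big(b^{-2}\rho(\cdot/b)\big)$. Then $\theta_1$ is smooth and subharmonic. The mean value inequality and $b\leq R$ give
\[
\theta_0\leq\theta_1\leq3+|y|/R .
\]
If $|x|\leq a$ and $|y|\leq b$, then
\[
\Delta\theta_1(\zeta)\geq\frac{c_0}{b^2}\int_{x-b}^{x+b}\frac{2a}{s^2+a^2}\,ds\geq\frac{4c_0}{5ab}.
\]
The function $\theta=\frac{5a}{c_0b}\,\theta_1$ has the required properties.
\end{proof}

\subsection{Resonant slabs and separation of the frequencies}\label{sec:cells}

Fix $0<T\leq1$ and a rectangle
\begin{equation}\label{eq:omega}
\omega=\prod_{j=1}^d(-r_j,r_j),\qquad 0<r_j\leq\pi .
\end{equation}
Set $r_D=T/2$, $L=A/r_D=2A/T$, and
\[
\cK=\{k\in\Z^d\setminus\{0\}:\ |k_j|\leq A/r_j\text{ for }1\leq j\leq d\}.
\]
To each $k\in\cK$ we attach the number $a_k=L+2|k|^2$ and the \emph{resonant slab}
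\begin{equation}\label{eq:slab}
\Sigma_k=\big\{z\in\C^d:\ |\Re(k\cdot z)|\leq a_k,\ \ |\Im(k\cdot z)|\leq|k|^2,\ \ |\eta_j|\leq A/r_j\text{ for }1\leq j\leq d\big\}.
\end{equation}
We use the following linear forms on $\C^D$, all of norm at most one:
\[
\alpha_j(Z)=\frac{r_jz_j}{A}\quad(1\leq j\leq D),\qquad\qquad\beta_k(Z)=\frac{k\cdot z}{|k|^2}\quad(k\in\cK).
\]
For $n\in\Z^d$ let $p_n=(n,|n|^2)\in\C^D$, and define
\[
\cK(n)=\{k\in\cK:\ |k\cdot n|\leq L+|k|^2\},\qquad
\cF_n=\{\alpha_1,\dots,\alpha_D\}\cup\{\beta_k:k\in\cK(n)\}.
\]
These forms define a norm and a \emph{cell} around $p_n$:
\[
\|v\|_n=\max_{\alpha\in\cF_n}|\alpha(v)|\leq|v|,\qquad\qquad U_n=\{Z\in\C^D:\ \|Z-p_n\|_n<1/2\}.
\]

\begin{lm}\label{lem:cells}
The cells have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The sets $U_n$, $n\in\Z^d$, are pairwise disjoint and form a locally finite family.
\item If $Z=(z,z_D)\in U_n$ and $k\in\cK(n)$, then $z\in\Sigma_k$.
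\item For each $n$ there is a linear automorphism $W_n$ of $\C^D$ such that
\begin{equation}\label{eq:W}
2\|v\|_n\leq|W_nv|\leq2D\|v\|_n\qquad\text{for all }v\in\C^D.
\end{equation}
\end{enumerate}
\end{lm}

\begin{proof}
(i) Each $U_n$ lies in the polydisc with centre $p_n$ and radii $A/(2r_j)$, so the family is locally finite. Suppose that $Z\in U_n\cap U_m$ with $k=m-n\neq0$. Then $|\alpha_j(p_m-p_n)|<1$ for all $j\leq D$. This gives $k\in\cK$ and $\big||m|^2-|n|^2\big|<L$. Since
\[
|m|^2-|n|^2=2k\cdot n+|k|^2=2k\cdot m-|k|^2,
\]
the vector $k$ belongs to both $\cK(n)$ and $\cK(m)$. Hence
\[
1=\beta_k(p_m-p_n)\leq|\beta_k(Z-p_n)|+|\beta_k(Z-p_m)|<1,
\]
a contradiction.

(ii) We have $|k\cdot(z-n)|<|k|^2/2$ and $|z_j-n_j|<A/(2r_j)$, while $k\cdot n$ is real and $|k\cdot n|\leq L+|k|^2$. The three conditions in \eqref{eq:slab} follow.

(iii) The finite family $\cF_n$ spans the dual of $\C^D$. Choose $\nu_1,\dots,\nu_D\in\cF_n$ whose determinant has maximal modulus. By Cramer's rule, every $\alpha\in\cF_n$ is a linear combination of the $\nu_i$ with coefficients of modulus at most one. Therefore
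\[
\|v\|_n^2\leq D\sum_{i=1}^D|\nu_i(v)|^2\leq D^2\|v\|_n^2 ,
\]
and we can take $W_n=2\sqrt D\,(\nu_1,\dots,\nu_D)$.
\end{proof}

\section{Sharp observability bounds for the free Schr\"odinger equation}

We first reduce \eqref{eq:obs} to the construction of one plurisubharmonic function. We then give two such constructions, and finally prove the lower bounds.

\subsection{From weights to observability}

We keep the notation of Section~\ref{sec:cells}.

\begin{df}\label{def:adm}
Let $S\geq0$. A smooth plurisubharmonic function $\Psi$ on $\C^d$ is an \emph{admissible weight of height $S$} if
\begin{equation}\label{eq:admsize}
-S\leq\Psi(z)\leq S+\sum_{j=1}^dr_j|\eta_j|\qquad\text{for all }z\in\C^d,
\end{equation}
and
\begin{equation}\label{eq:admcurv}
\Levi\Psi(z;v)\geq A_0\frac{|k\cdot v|^2}{|k|^4}\qquad\text{for all }k\in\cK,\ z\in\Sigma_k,\ v\in\C^d.
\end{equation}
\end{df}

\begin{pr}\label{prop:criterion}
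Let $\omega$ be as in \eqref{eq:omega}, let $0<T\leq1$, and put $r_*=\min_{1\leq j\leq D}r_j$. If there is an admissible weight of height $S$, then
\[
\Cobs(T,\omega)\leq C\,r_*^{-2d-4}e^{2S}.
\]
\end{pr}

\begin{proof}
By density and conservation of the $L^2$ norm, it is enough to treat finite sums
\[
u(t,x)=\sum_nc_ne^{i(n\cdot x+|n|^2t)}
\]
on the time interval $(-T/2,T/2)$. We write $\|c\|^2=\sum_n|c_n|^2$. Let $\Psi$ be the admissible weight, regarded as a function on $\C^D$ that does not depend on $z_D$.

\medskip

\emph{Step 1: A weight with a pole at each $p_n$.} Put $\langle y\rangle=\sqrt{1+y^2}$ and
\[
\Phi(Z)=\frac A2\sum_{j=1}^D\Big\langle\frac{r_j\eta_j}A\Big\rangle,
\qquad\text{so that}\qquad
0\leq\Phi(Z)\leq\frac{AD}2+\frac12\sum_{j=1}^Dr_j|\eta_j| .
\]
Its Levi form is
\[
\Levi\Phi(Z;v)=\frac A8\sum_{j=1}^D\Big\langle\frac{r_j\eta_j}A\Big\rangle^{-3}|\alpha_j(v)|^2\geq\kappa(Z)|v|^2,
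\qquad
\kappa(Z):=\min_{1\leq j\leq D}\frac{r_j^2}{8A}\Big\langle\frac{r_j\eta_j}A\Big\rangle^{-3}.
\]
On each $U_n$ we have $\langle r_j\eta_j/A\rangle^{-3}\geq1/3$. Since $A=24A_0$, it follows that
\[
\Levi\Phi(Z;v)\geq A_0\sum_{j=1}^D|\alpha_j(v)|^2\quad\text{and}\quad\kappa(Z)\geq c\,r_*^2\qquad\text{for }Z\in U_n .
\]
By Lemma~\ref{lem:cells}(ii) and \eqref{eq:admcurv}, we also have $\Levi\Psi(Z;v)\geq A_0|\beta_k(v)|^2$ on $U_n$ for every $k\in\cK(n)$. Both Levi forms are nonnegative, so
\begin{equation}\label{eq:curvcell}
\Levi(\Phi+\Psi)(Z;v)\geq A_0\|v\|_n^2\qquad\text{for }Z\in U_n .
\end{equation}

Now define
\[
\Gamma(Z)=\sum_{n\in\Z^d}\gamma\big(W_n(Z-p_n)\big)\leq0 .
\]
By \eqref{eq:W}, the term of index $n$ has compact support in $U_n$. The cells are disjoint, so \eqref{eq:gamma} and \eqref{eq:W} give $\Levi\Gamma(Z;v)\geq-A_0\|v\|_n^2$ on $U_n$. Together with \eqref{eq:curvcell}, this shows that $\Phi+\Psi+\Gamma$ is plurisubharmonic on $\C^D$. Therefore
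\[
\varphi=2\Phi+\Psi+\Gamma
\]
is plurisubharmonic, and it satisfies
\begin{equation}\label{eq:phi}
\Levi\varphi(Z;v)\geq\kappa(Z)|v|^2,\qquad\qquad\varphi(Z)\leq AD+S+2\sum_{j=1}^Dr_j|\eta_j| .
\end{equation}

\medskip

\emph{Step 2: Interpolation.} Let
\[
f(Z)=\sum_nc_n\,\chi\big(W_n(Z-p_n)\big)\in C_c^\infty(\C^D).
\]
Then $f=c_n$ near $p_n$, for every $n\in\Z^d$. On $U_n$ we have $|f|+|\bar\partial f|\leq C|c_n|$, because $\|W_n\|\leq2D$. Wherever $\bar\partial f\neq0$ in $U_n$ we have $|W_n(Z-p_n)|\geq1/2$, hence $\Gamma\geq-2D\log2$ and $\varphi\geq-S-C$. The volume of $U_n$ is at most $Cr_*^{-2D}$. Consequently
\[
\int_{\C^D}|f|^2\leq Cr_*^{-2D}\|c\|^2,\qquad\qquad
\int_{\C^D}|\bar\partial f|^2\kappa^{-1}e^{-\varphi}\leq Cr_*^{-2D-2}e^{S}\|c\|^2 .
\]
Let $g$ be given by Theorem~\ref{thm:hormander}. Then $F=f-g$ is entire, and $g$ is holomorphic near each $p_n$. Since $|g|^2e^{-\varphi}$ is integrable near $p_n$ and $e^{-\varphi}$ is not, $g(p_n)=0$. Thus
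\[
F(p_n)=c_n\qquad\text{for all }n\in\Z^d .
\]
Moreover, by \eqref{eq:phi},
\[
\int_{\C^D}|F|^2e^{-2\sum_jr_j|\eta_j|}\leq2\int_{\C^D}|f|^2+Ce^S\int_{\C^D}|g|^2e^{-\varphi}\leq Cr_*^{-2D-2}e^{2S}\|c\|^2 .
\]

\medskip

\emph{Step 3: Duality.} By Lemma~\ref{lem:PW}, $F$ is the Fourier--Laplace transform of a function $h(x,t)$ that vanishes almost everywhere outside $\Omega=\omega\times(-T/2,T/2)$ and satisfies $\|h\|_{L^2}^2\leq Cr_*^{-2D-2}e^{2S}\|c\|^2$. Hence
\[
\|c\|^2=\sum_n\overline{c_n}\,F(p_n)=\int_\Omega h\,\overline u\,dx\,dt\leq Cr_*^{-D-1}e^{S}\,\|c\|\,\|u\|_{L^2(\Omega)} .
\]
Since $\|u(0)\|_{L^2(\T^d)}^2=(2\pi)^d\|c\|^2$ and $2D+2=2d+4$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rect}}\label{sec:rect}

After a translation, $\omega$ has the form \eqref{eq:omega}. Let $r_{\min}=\min_{j\leq d}r_j$. Since $r_j\leq\pi\leq A$, we have
\begin{equation}\label{eq:count}
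r_{\min}\geq c|\omega|,\qquad\qquad N:=\#\cK\leq\prod_{j=1}^d\frac{3A}{r_j}\leq\frac C{|\omega|}.
\end{equation}
Define the mass of the slab $\Sigma_k$ and the total mass by
\[
m_k=\frac{a_k}{|k|^2}=2+\frac L{|k|^2},\qquad\qquad m=\sum_{k\in\cK}m_k .
\]
Separating the vectors with $|k|\leq N^{1/d}$ from the others, we get
\[
\sum_{k\in\cK}\frac1{|k|^2}\leq\sum_{k\in\Z^d,\ 0<|k|\leq N^{1/d}}\frac1{|k|^2}+N^{1-2/d}\leq C\sigma .
\]
Hence
\begin{equation}\label{eq:mass}
m\leq C\Big(\frac1{|\omega|}+\frac\sigma T\Big),\qquad\text{and also}\qquad m\leq3LN .
\end{equation}

For a parameter $R>0$, set
\[
\Psi(z)=A_0\sum_{k\in\cK}\theta_{a_k,|k|^2,R}(k\cdot z).
\]
Each term is smooth and plurisubharmonic. By \eqref{eq:thetacurv}, the term of index $k$ alone gives \eqref{eq:admcurv} on $\Sigma_k$. For $k\in\cK$ we have
\[
|\Im(k\cdot z)|\leq\sum_{j=1}^d\frac A{r_j}|\eta_j|\leq\frac A{r_{\min}^2}\sum_{j=1}^dr_j|\eta_j| .
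\]
So \eqref{eq:thetasize} and $a_k\geq L$ yield
\[
-Cm\log\Big(2+\frac RL\Big)\leq\Psi(z)\leq Cm+\frac{C_1m}{R\,r_{\min}^2}\sum_{j=1}^dr_j|\eta_j| ,
\]
where $C$ and $C_1$ depend only on $d$. Choose $R=C_1m/r_{\min}^2$. By \eqref{eq:count} and \eqref{eq:mass}, $R/L\leq C|\omega|^{-3}$. Thus $\Psi$ is admissible with height $S\leq Cm\ell$.

Finally $r_*\geq cT|\omega|$, so Proposition~\ref{prop:criterion} gives
\[
\log\Cobs(T,\omega)\leq Cm\ell+C\ell+C\log(1/T).
\]
With \eqref{eq:mass} and $\sigma\geq1$, this proves \eqref{eq:rect}. Since $\sigma\leq1/|\omega|$ and $T\leq1$, \eqref{eq:rectsimple} follows. \qed

\subsection{Small cubes in dimension at least three}\label{sec:cube}

We now remove the factor $\ell$ when $\omega$ is a cube and $d\geq3$.

\begin{pr}\label{prop:cube}
Let $d\geq3$, $0<r\leq1/2$ and $0<T\leq r^2$. Then
\[
\log\Cobs\big(T,(-r,r)^d\big)\leq CM,\qquad\text{where }M=\frac{r^{2-d}}{T}.
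\]
\end{pr}

\begin{proof}
We use the notation of Section~\ref{sec:cells} with $r_1=\dots=r_d=r$, and write $\eta=(\eta_1,\dots,\eta_d)$ and $b=A/r$. The assumption $T\leq r^2$ gives $M\geq r^{-d}$, and $L\leq a_k\leq C/T$ for all $k\in\cK$.

Let $K$ range over the powers of two with $1\leq K\leq\sqrt d\,b$. The sets
\[
\cK_K=\{k\in\cK:\ K\leq|k|<2K\}
\]
partition $\cK$. Put
\[
\delta_K=Kr,\qquad\eps_K=\delta_K\log\Big(2+\frac1{\delta_K}\Big),\qquad\Lambda_K=b\,\delta_K^3M .
\]
The numbers $\delta_K$ form a geometric progression in $[r,\sqrt d\,A]$, so
\begin{equation}\label{eq:sumeps}
\sum_K\delta_K+\sum_K\eps_K\leq C .
\end{equation}
Since $d\geq3$, we have $\delta_K^3M\geq r^{3-d}\geq1$. Hence $\Lambda_K\geq b$.

\medskip

\emph{Step 1: Two weights at each scale.} For a parameter $R>0$, define the smooth plurisubharmonic functions
\[
P_K(z)=2A_0\sum_{k\in\cK_K}\theta_{a_k,|k|^2,KR}(k\cdot z),\qquad\qquad
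Q_K(z)=A_0\frac{b^2}{K^2}\sum_{j=1}^d\theta_{\Lambda_K,b,R}(z_j).
\]
Let $k\in\cK_K$ and $z\in\Sigma_k$, so that $|\eta_j|\leq b$ for all $j$. By \eqref{eq:thetacurv},
\begin{align}
\Levi P_K(z;v)&\geq2A_0\frac{|k\cdot v|^2}{|k|^4},\label{eq:curvP}\\
\Levi Q_K(z;v)&\geq A_0\frac{|v|^2}{K^2}\geq A_0\frac{|k\cdot v|^2}{|k|^4}\qquad\text{if moreover }|z|\leq\Lambda_K .\label{eq:curvQ}
\end{align}
The masses of the two weights satisfy
\[
\sum_{k\in\cK_K}\frac{a_k}{|k|^2}\leq C\frac{K^{d-2}}T=C\delta_K^{d-2}M\leq C\delta_KM,
\qquad\qquad
\frac{b^2}{K^2}\cdot\frac{\Lambda_K}b=A^2\delta_KM .
\]
By \eqref{eq:thetasize}, it follows that
\begin{equation}\label{eq:upPQ}
\max\big(P_K(z),Q_K(z)\big)\leq C\delta_KM\Big(1+\frac{|\eta|}R\Big),
\end{equation}
with $C$ independent of $R$. In view of \eqref{eq:sumeps}, we can fix $R=C_*M/r$, with $C_*\geq1$ depending only on $d$, so that
\begin{equation}\label{eq:upsum}
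\sum_K\max\big(P_K(z),Q_K(z)\big)\leq CM+r|\eta| .
\end{equation}

\medskip

\emph{Step 2: Size of the two weights.} We claim that, for some $C_2$ depending only on $d$,
\begin{align}
Q_K(z)&\geq-C_2\eps_KM&&\text{for all }z,\label{eq:Qlow}\\
Q_K(z)&\leq C_2\eps_KM&&\text{if }|\eta_j|\leq b\text{ for all }j,\label{eq:Qup}\\
P_K(z)&\geq-C_2\eps_KM&&\text{if }|z|\geq\Lambda_K .\label{eq:Plow}
\end{align}
We have $R/\Lambda_K=C_*/(A\delta_K^3)$, so
\begin{equation}\label{eq:RLambda}
\log\Big(2+\frac{\sqrt d\,R}{\Lambda_K}\Big)\leq C\log\Big(2+\frac1{\delta_K}\Big).
\end{equation}
Thus \eqref{eq:Qlow} follows from \eqref{eq:thetasize}. Estimate \eqref{eq:Qup} follows from \eqref{eq:upPQ}, because $b\leq CR$ and $\delta_K\leq2\eps_K$.

To prove \eqref{eq:Plow}, we start from \eqref{eq:thetasize}, which gives
\begin{equation}\label{eq:Psum}
P_K(z)\geq-\frac C{TK^2}\sum_{k\in\cK_K}\log\Big(2+\frac{KR}{\max(L,|k\cdot z|)}\Big).
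\end{equation}
If $|z|\geq\Lambda_K$, then $|z_j|\geq\Lambda_K/\sqrt d$ for some $j$. The set $\cK_K$ is covered by at most $(4K)^{d-1}$ lines parallel to the $j$-th axis, each of which contains at most $4K$ of its points. On one such line $k\cdot z=z_j(k_j-\zeta_0)$ for a fixed $\zeta_0\in\C$. Label the points of $\cK_K$ on this line by $i=0,1,2,\dots$, in increasing order of $|k_j-\Re\zeta_0|$. The point with label $i$ satisfies $|k_j-\Re\zeta_0|\geq i/2$, and therefore $|k\cdot z|\geq i\Lambda_K/(2\sqrt d)$. So the contribution of this line to the sum in \eqref{eq:Psum} is at most
\begin{align*}
\log\Big(2+\frac{KR}L\Big)+\sum_{i=1}^{4K}\log\Big(2+\frac{2\sqrt d\,KR}{i\Lambda_K}\Big)
&\leq C\log\frac1r+\sum_{i=1}^{4K}\log\frac{4K}i+4K\log\Big(2+\frac{\sqrt d\,R}{\Lambda_K}\Big)\\
&\leq C\log\frac1r+CK\log\Big(2+\frac1{\delta_K}\Big).
\end{align*}
Here we used $KR/L\leq Cr^{-d}$, the inequality $\sum_{i\leq4K}\log(4K/i)\leq4K$, and \eqref{eq:RLambda}. Summing over the lines, we obtain
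\[
P_K(z)\geq-CM\Big(\delta_K^{d-3}\,r\log\frac1r+\delta_K^{d-2}\log\Big(2+\frac1{\delta_K}\Big)\Big).
\]
The function $s\mapsto s\log(2+1/s)$ is increasing and $r\leq\delta_K$, so $r\log(1/r)\leq\eps_K$. Since $d\geq3$ and $\delta_K\leq C$, this proves \eqref{eq:Plow}.

\medskip

\emph{Step 3: Gluing.} Define
\[
\widetilde Q_K=Q_K-2C_2\eps_KM,\qquad\quad\Psi_K=\log\big(e^{P_K}+e^{\widetilde Q_K}\big),\qquad\quad\Psi=\sum_K\Psi_K .
\]
With $\mu=e^{P_K}/(e^{P_K}+e^{\widetilde Q_K})\in(0,1)$, a direct computation gives
\[
\Levi\Psi_K(z;v)=\mu\,\Levi P_K(z;v)+(1-\mu)\,\Levi Q_K(z;v)+\mu(1-\mu)\Big|\sum_{j=1}^dv_j\frac{\partial(P_K-Q_K)}{\partial z_j}\Big|^2 .
\]
In particular, each $\Psi_K$ is smooth and plurisubharmonic.

Let $k\in\cK_K$ and $z\in\Sigma_k$. If $|z|\leq\Lambda_K$, then \eqref{eq:curvP} and \eqref{eq:curvQ} give $\Levi\Psi_K(z;v)\geq A_0|k\cdot v|^2/|k|^4$. If $|z|>\Lambda_K$, then $P_K(z)\geq\widetilde Q_K(z)$ by \eqref{eq:Qup} and \eqref{eq:Plow}. In that case $\mu\geq1/2$, and \eqref{eq:curvP} alone gives the same bound. Hence $\Psi$ satisfies \eqref{eq:admcurv}.

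By \eqref{eq:Qlow},
\[
-3C_2\eps_KM\leq\widetilde Q_K\leq\Psi_K\leq\log2+\max(P_K,Q_K).
\]
There are at most $C\log(1/r)\leq CM$ values of $K$. So \eqref{eq:sumeps} and \eqref{eq:upsum} give
\[
-CM\leq\Psi(z)\leq CM+r\sum_{j=1}^d|\eta_j| .
\]
Thus $\Psi$ is admissible with height $CM$. Since $r_*=T/2$ and $\log(2/T)\leq2M$, Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\subsection{Lower bounds}

The next lemma provides solutions that are very small on $(0,T)\times B(0,r)$.

\begin{lm}\label{lem:flat}
Let $d\geq2$ and $0<r,T\leq1$. Let $\lambda,N\geq1$ be integers, and put
\[
X=\sqrt d\,\lambda r,\qquad Y=d\lambda^2T,\qquad J=\lceil e^2Y\rceil .
\]
Assume that $X\leq Y$ and $2N^{d-1}(N+J)\leq\lambda^d$. Then
\begin{equation}\label{eq:flat}
\Cobs\big(T,B(0,r)\big)\geq c\,\lambda^{-d}\Big(\Big(\frac{eX}N\Big)^N+e^{-6Y}\Big)^{-2}.
\end{equation}
\end{lm}

\begin{proof}
The solutions $u=\sum_{\max_j|n_j|\leq\lambda}c_ne^{i(n\cdot x+|n|^2t)}$ form a space of dimension $(2\lambda+1)^d>\lambda^d$. Hence one of them, normalized by $\sum|c_n|^2=1$, satisfies the $2N^{d-1}(N+J)$ linear conditions
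\[
\partial_t^j\partial_x^\alpha u(0,0)=0\qquad\text{for }0\leq j<N+J,\quad\alpha_d\in\{0,1\},\quad0\leq\alpha_1,\dots,\alpha_{d-1}<N .
\]
By the equation, $\partial_{x_d}^{2q}u=\big(i\partial_t-\sum_{l<d}\partial_{x_l}^2\big)^qu$ for every $q\geq0$. Expanding this identity, we deduce that
\begin{equation}\label{eq:jets}
\partial_t^j\partial_x^\alpha u(0,0)=0\qquad\text{for all }j<J\text{ and all }|\alpha|<N .
\end{equation}

Let $E=\sum|c_n|\leq(3\lambda)^{d/2}$. Fix $x$ with $|x|\leq r$ and $t\in[0,T]$, and let $\partial_{(x)}$ denote differentiation along the constant vector $x$. For all $l,j\geq0$ we have
\[
\sup\big|\partial_{(x)}^{\,l}\partial_t^ju\big|\leq EX^l(Y/T)^j .
\]
For $l<N$, Taylor's formula in time and \eqref{eq:jets} give $|\partial_{(x)}^{\,l}u(t,0)|\leq EX^lY^J/J!$. Taylor's formula in space then gives
\[
|u(t,x)|\leq E\Big(\frac{X^N}{N!}+e^X\frac{Y^J}{J!}\Big)\leq E\Big(\Big(\frac{eX}N\Big)^N+e^{-6Y}\Big).
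\]
In the last step we used $Y^J/J!\leq(eY/J)^J\leq e^{-J}\leq e^{-7Y}$ and $X\leq Y$. Since $\|u(0)\|_{L^2(\T^d)}^2=(2\pi)^d$, inserting $u$ in \eqref{eq:obs} proves \eqref{eq:flat}.
\end{proof}

\begin{pr}\label{prop:lower}
The lower bounds in \eqref{eq:ball3} and \eqref{eq:ball2} hold if $r_0$ is small enough.
\end{pr}

\begin{proof}
We may take $x_0=0$. In both cases we first fix a small $\eps\in(0,1)$ depending only on $d$, and then choose $r_0$ small in terms of $\eps$ and $d$.

\medskip

\emph{The case $d\geq3$.} Take $\lambda=\lfloor\eps r^{1-d}/T\rfloor$ and $N=\lceil e^2X\rceil$. For $r\leq r_0$ we have $\lambda T\geq1$ and
\[
1\leq\frac{\eps}{2r}\leq\frac{\eps\,r^{2-d}}{2T}\leq X\leq Y .
\]
Hence $N\leq C\lambda r$ and $N+J\leq C\lambda^2T$, with $C$ independent of $\eps$. Therefore
\[
2N^{d-1}(N+J)\leq C\lambda^{d+1}r^{d-1}T\leq C\eps\lambda^d\leq\lambda^d
\]
if $\eps$ is small. Since $(eX/N)^N\leq e^{-N}\leq e^{-6X}$, Lemma~\ref{lem:flat} gives $\Cobs\geq c\lambda^{-d}e^{12X}$. Moreover $\lambda\leq X/r\leq2X^2/\eps$, and $X\geq\eps/(2r_0)$ is as large as we wish. Thus $\log\Cobs\geq X\geq\eps r^{2-d}/(2T)$.

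\medskip

\emph{The case $d=2$.} The constant solution shows that $\Cobs\geq r^{-2}$. This gives the result when $T\geq\eps/20$. Assume now that $T<\eps/20$, and take
\[
\lambda=\Big\lceil\frac1{T\sqrt r}\Big\rceil\leq\frac2{T\sqrt r},\qquad\qquad N=\Big\lfloor\frac\eps T\Big\rfloor\geq\max\Big(20,\frac\eps{2T}\Big).
\]
Then $X\leq3\sqrt r/T$ and $Y\geq2/(rT)$, so $\max(X,N)\leq Y$. It follows that
\[
2N(N+J)\leq CNY\leq C\eps\lambda^2\leq\lambda^2
\]
if $\eps$ is small. For $r\leq r_0$ we have $eX/N\leq6e\sqrt r/\eps\leq r^{1/4}$. Also $e^{-6Y}\leq r^{N/4}$, because $N\log(1/r)\leq1/(rT)$. Lemma~\ref{lem:flat} and $T\geq\eps/(2N)$ give
\[
\Cobs\geq c\,rT^2r^{-N/2}\geq\frac{c\,\eps^2}{4N^2}\,r^{1-N/2}\geq r^{-N/4},
\]
where the last inequality holds for all $N\geq20$ if $r_0$ is small. Hence $\log\Cobs\geq\eps\log(1/r)/(8T)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:ball} and Corollary~\ref{cor:eigen}}

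\begin{proof}[Proof of Theorem~\ref{thm:ball}]
The lower bounds are Proposition~\ref{prop:lower}. For the upper bounds, note that $B(x_0,r)$ contains a translate of the cube $(-r',r')^d$, where $r'=r/\sqrt d$. If $d=2$, we apply Theorem~\ref{thm:rect} to this square, whose area is $2r^2$. If $d\geq3$, we apply Proposition~\ref{prop:cube} to this cube with the time $T'=\min(T,r'^2)$. Since $\Cobs$ is nonincreasing in time, we obtain
\[
\log\Cobs\big(T,B(x_0,r)\big)\leq\frac{C\,r'^{\,2-d}}{T'}\leq C\Big(\frac{r^{2-d}}T+r^{-d}\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
We have $|e^{-it\Delta}f|=|f|$, so \eqref{eq:eigen} is the upper bound in \eqref{eq:ball3} with $T=1$.

Now assume that $\|f\|_{L^2(\T^d)}=1$ and that all derivatives of $f$ of order less than $N\geq1$ vanish at $x_0$. The Fourier coefficients of $f$ are supported on the sphere of radius $\lambda$, and their $\ell^1$ norm is at most $C\lambda^{d/2}$. Taylor's formula gives
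\[
\sup_{B(x_0,r)}|f|\leq C\lambda^{d/2}\frac{(\lambda r)^N}{N!}\leq C\lambda^{d/2}\Big(\frac{e\lambda r}N\Big)^N .
\]
Choose $r=r_0\lambda^{-1/(d+1)}$. If $N\leq e^2\lambda r$, then $N\leq C\lambda^{d/(d+1)}$. Otherwise \eqref{eq:eigen} yields $1\leq C\lambda^d\exp(Cr^{-d}-2N)$, and again $N\leq C\lambda^{d/(d+1)}$.
\end{proof}

\end{document}
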